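# Genera of components of fiber products and Zieve's near-injectivity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zieve's conjecture that every nonconstant rational function over $\mathbb Q$ is at most 16-to-1 on rational points, over all but finitely many values. For arbitrary maps of curves over $\mathbb Q$ the sharp bound is 32, and over a number field there is a bound depending only on the degree of the field. The proof rests on a Hurwitz-type bound for components of fiber powers, obtained from an isoperimetric inequality. A second isoperimetric inequality gives two-sided estimates for the genus of every component of a curve $A(x)=B(y)$. We also prove that rational functions of degree at least two whose orbits have infinite intersection have a common iterate.

## 1. Introduction

Unless embedded in a surface, curves are smooth, projective and geometrically connected, in characteristic zero. Maps between curves are nonconstant. We write $\chi=2-2g$, and $N_f$ for the geometric Galois closure of a map $f$.

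### Previous results

Let $A,B$ be rational functions of degrees $n,m$. Pakovich [P1] showed that if $A(x)=B(y)$ is irreducible and $g(N_A)\ge2$, then its genus exceeds $(m-84n+168)/84$. For a component of degree $k>1$ in $x$ of a possibly reducible curve, he obtained
$$g>2-k+\frac{m}{n(n-1)\cdots(n-k+1)}.$$
This assumes that the fiber power $A(x_1)=\dots=A(x_k)$ has no component of genus at most 1 outside the big diagonal. Irreducible curves $A(x)=B(y)$ of large degree and genus at most 1 are treated in [KLW]. For polynomials much more is known [BT, BKN].

By Faltings' theorem, low genus components of fiber powers govern the failure of injectivity on rational points. Zieve conjectured that every nonconstant $A\in\mathbb Q(x)$ is at most 16-to-1 over all but finitely many values (see [NZ, §1]). The polynomial case is due to Carney, Hortsch and Zieve. Neftin [N] announced a bound of 32 in sufficiently large degree, in work with Do, Segol and Zieve. The main tool for the problem has been the classification of monodromy groups of indecomposable covers of large degree [NZ], which uses the classification of finite simple groups.

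### New results

**Theorem A.** *Let $h:X\to Y$ be a map of curves over a number field $K$. For all but finitely many $y\in Y(K)$, the number of $K$-points in $h^{-1}(y)$ is at most a constant depending only on $[K:\mathbb Q]$. For $K=\mathbb Q$ this number is at most $32$, and at most $16$ if $g(X)=0$. Both constants are best possible.*

This uses the theorems of Mazur and Merel, and extends them from isogenies to all maps of curves. Its geometric source is the following result.

**Theorem B.** *Let $u_1,\dots,u_k:E\to X$ be distinct maps of complex curves with $hu_1=\dots=hu_k$ for some map $h$, and let $d$ be their common degree. Let $f:X\to C$ be the right factor of $h$ defined by the field*
$$\{\varphi\in\mathbb C(X):\varphi u_1=\dots=\varphi u_k\}.$$
*Suppose that $g(N_f)\ge2$. If $k\ge41$, then $g(E)\ge2$. If $k\ge112$, then*
$$dk\le84\,(g(E)-1).$$

Equality holds for the automorphisms of a Hurwitz curve. For $k\ge 41$ the theorem decides exactly when Pakovich's hypothesis fails. The $k$-th fiber power of $h$ has a component of genus at most 1 outside the big diagonal if and only if $h$ has a right factor $f$ with $\deg f\ge k$ and $g(N_f)\le1$.

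Next let $E$ be the normalization of any component of $A(x)=B(y)$, and let $a,b$ be the degrees of the functions $x,y$ on $E$. By Lüroth's theorem we may cancel a common left factor of $A$ and $B$ so that $A(x)=B(y)$ generates $\mathbb C(x)\cap\mathbb C(y)\subset\mathbb C(E)$. Call $\theta:\mathbb P^1\to\{1,2,\dots,\infty\}$ *Euclidean* if $\sum_c(1-1/\theta_c)=2$. With $e_A$ denoting the ramification index, put
$$\Delta_\theta(A)=\sum_{z\in\mathbb P^1}\Bigl|1-\frac{e_A(z)}{\theta_{A(z)}}\Bigr|,\qquad \Delta=\min_{\theta\text{ Euclidean}}\bigl(a\Delta_\theta(A)+b\Delta_\theta(B)\bigr).$$

**Theorem C.** *With this normalization,*
$$\tfrac1{1680}\min(ab,\Delta)\le g(E)+a+b\le5\min(ab,\Delta).$$

Thus the Castelnuovo bound $g\le(a-1)(b-1)$ has the right order of magnitude unless $A$ and $B$ are ramified nearly like power, Chebyshev or Lattès maps. No irreducibility or indecomposability is assumed. The lower bound has content only when both $a$ and $b$ are large.

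Our last theorem settles the dynamical problem that motivates [P1]. Exponents denote iterates.

**Theorem D.** *Let $A,B\in\mathbb C(z)$ have degree at least $2$, and let $x_0,y_0\in\mathbb P^1(\mathbb C)$. Let $\Gamma\subset\mathbb P^1\times\mathbb P^1$ be an irreducible curve, neither horizontal nor vertical, containing infinitely many of the points $(A^i(x_0),B^j(y_0))$, $i,j\ge0$. Then $(A^r,B^s)(\Gamma)=\Gamma$ for some $r,s\ge1$. In particular, if an orbit of $A$ and an orbit of $B$ have infinite intersection, then $A^r=B^s$ for some $r,s\ge1$.*

The last assertion was known for polynomials [GTZ] and for tame rational functions [P2]. Restricting to $i=j$ gives the dynamical Mordell–Lang problem for split maps, for which see [XYZ] and the recent preprint [Z]. Theorem D allows independent exponents. Its proof does not depend on Theorems A–C.

None of our proofs uses the classification of finite simple groups.

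## 2. Ramification and isoperimetry

Let $N\to C$ be a Galois cover of complex curves with group $G$. Taking fibers over a non-branch point identifies covers of $C$ dominated by $N$ with transitive $G$-sets, and maps over $C$ with $G$-maps. Two such maps that agree at one point of the fiber are equal.

For $c\in C$, let $\sigma_c$ generate an inertia group and let $\nu_c$ be its order. Write $e_c(\omega)$ for the length of the $\sigma_c$-cycle through a point $\omega$ of a $G$-set. Cycles correspond to points above $c$, and their lengths are the ramification indices.

Suppose that $u:E\to X$ has degree $d$ and corresponds to the $G$-map $\Lambda\to\Omega$. The Riemann–Hurwitz formula and the orbit-counting lemma give
$$d\chi(X)-\chi(E)=\sum_c\sum_{\lambda\in\Lambda}\Bigl(\frac1{e_c(u\lambda)}-\frac1{e_c(\lambda)}\Bigr)=\sum_c\frac1{\nu_c}\sum_{\tau\in\langle\sigma_c\rangle}\bigl(d|\Omega^\tau|-|\Lambda^\tau|\bigr).\tag{1}$$
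Here superscripts denote fixed sets. All terms are nonnegative.

A *signature* is a function $c\mapsto m_c\in\{1,2,\dots\}$ equal to 1 at all but finitely many points. Its *entries* are its values greater than 1. Put $\chi(m)=\chi(C)-\sum_c(1-1/m_c)$, so that $\chi(N)=|G|\chi(\nu)$. We use three classical facts.

* If $\chi(m)>-1/42$, then $\chi(m)\ge0$.
* If $\chi(m)=0$, then all entries are at most 6.
* If $\chi(m)>0$, then $C=\mathbb P^1$, and $m$ has at most two entries, or is $(2,2,l)$, or is $(2,3,l)$ with $3\le l\le5$.

We will interpret (1) as the size of a boundary in a graph. The first lemma uses the method of atoms of Mader, Watkins and Hamidoune; see [H], and [WZ] for bipartite graphs.

Consider a finite connected simple bipartite graph on which $G$ acts, transitively on each of the sides $P,Q$. Let $\mu$ be the uniform probability measure on either side. The neighborhoods of all vertices have the same measure $\delta$, the edge density. A *gap* is a pair of nonempty sets $S\subset P$, $T\subset Q$ with no edge between them. Its *width* is $1-\mu(S)-\mu(T)$.

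**Lemma 1.** *Suppose that gaps exist, and let $w$ be their least width. Then one side has a $G$-invariant partition into blocks, of measure $\beta$ say, such that each vertex on the other side has neighbors in exactly $t\ge2$ blocks, and*
$$w=(t-1)\beta\ge(1-1/t)\,\delta.$$

*Proof.* Among all sets occurring in gaps of width $w$, choose one of least measure $\beta$. By symmetry we may suppose that it is $S\subset P$, in the gap $(S,T)$. Then $\mu(S)\le\mu(T)$, and $T$ consists of all vertices of $Q$ with no neighbor in $S$.

Let $(S',T')$ be a translate of $(S,T)$ with $S\cap S'\neq\emptyset$. Then $(S\cap S',T\cup T')$ is a gap, so
$$\mu(T\cup T')\le\mu(S)+\mu(T)-\mu(S\cap S')<2\mu(T).$$
Hence $T\cap T'\ne\emptyset$, and $(S\cup S',T\cap T')$ is also a gap. The widths of these two gaps add up to $2w$, so both equal $w$. Minimality of $S$ gives $S=S'$.

The translates of $S$ therefore partition $P$. All vertices of $Q$ have neighbors in the same number $t$ of blocks. We have $t\ge2$, since the graph is connected and $S\ne P$. Double counting gives $1-\mu(T)=t\beta$, so $w=(t-1)\beta$. Finally $\delta\le t\beta$. ∎

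The second lemma uses path averaging, as in [BS, CS].

**Lemma 2.** *Suppose in addition that $G$ is transitive on edges. Let the vertices of $P$ have degree $a$ and those of $Q$ have degree $b$. If a set $S$ of vertices contains exactly $s\le|P|/2$ points of $P$, then at least $a\min(s,b)/10$ edges join $S$ to its complement.*

*Proof.* Assume $s>0$, and put $n=|P|$ and $r=\lceil4s/b\rceil$. Each $p\in P$ has at least $2s$ points of $P$ within distance $2r$. This is clear if all of $P$ is that close. Otherwise there is a geodesic $p,q_1,p_1,\dots,q_r,p_r$. The neighborhoods of $q_1,q_3,q_5,\dots$ are disjoint and supply at least $rb/2\ge2s$ such points.

Choose uniformly an ordered pair in $P$ at distance at most $2r$, and then choose uniformly a geodesic joining it. With probability at least $s/n$, exactly one endpoint lies in $S$. By edge-transitivity, a given edge is used with probability at most $2r/(na)$. So at least $sa/(2r)$ edges leave $S$. Now use $r\le5\max(1,s/b)$. ∎

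## 3. Proof of Theorem B

A *configuration of size $k$* consists of distinct maps $u_1,\dots,u_k:E\to X$ and a map $f:X\to C$ such that $F=fu_i$ is independent of $i$. Call it *reduced* if:

1. the fields $u_i^*\mathbb C(X)$ generate $\mathbb C(E)$;
2. every function $\varphi$ on $X$ with $\varphi u_1=\dots=\varphi u_k$ comes from $C$.

Any configuration can be reduced by replacing $E$ with a quotient and $f$ with a right factor. This preserves any field of definition $K$, because the equations in condition 2 are $K(C)$-linear. By Riemann–Hurwitz, it suffices to prove Theorem B for reduced configurations.

Fix one, with $n=\deg f$, $d=\deg u_i$ and $N=N_f$. By condition 1, $N$ dominates $E$. Let $\Omega,\Lambda$ be the fibers of $f,F$. They are faithful transitive $G$-sets of sizes $n$ and $nd$.

Join each $\lambda\in\Lambda$ to the $k$ distinct points $u_i\lambda\in\Omega$. This bipartite graph has density $k/n$. It is connected by condition 2, since its set of components is a quotient of $\Omega$ on which all the $u_i$ agree.

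Let $m_c$ be the least ramification index of $F$ above $c$. The least common multiple of these indices is $\nu_c$. Call $c$ *irregular* if $m_c<\nu_c$. Riemann–Hurwitz for $F$ gives
$$\chi(E)\le nd\,\chi(m),\quad\text{strictly if there is an irregular point.}\tag{2}$$

Let $c$ be irregular. Let $\rho_c$ be the proportion of elements of $\langle\sigma_c\rangle$ that are nontrivial and fix a point of $\Lambda$. Equivalently, it is the proportion of residues modulo $\nu_c$ that are nonzero and divisible by some ramification index of $F$ above $c$. Thus
$$\rho_c\ge\frac1{m_c}-\frac1{\nu_c}\ge\frac1{2m_c}.$$

If $\tau\ne1$ fixes a point of $\Lambda$, then $(\Omega\setminus\Omega^\tau,\Lambda^\tau)$ is a gap of width $(d|\Omega^\tau|-|\Lambda^\tau|)/(nd)$. Put $\kappa=nw$, with $w$ as in Lemma 1. That lemma and (1) give
$$\kappa\ge(1-1/t)k\ge k/2,\qquad \kappa\rho_c\le2-\chi(E)/d.\tag{3}$$
Consequently
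$$k\le4m_c\bigl(2-\chi(E)/d\bigr)\quad\text{for every irregular }c.\tag{4}$$

Assume from now on that $g(N)\ge2$, that is, $\chi(\nu)<0$. We use the following observation twice.

> $(*)$ Suppose that $\chi(m)\ge0$ and that $m_c\ge3$ at every irregular point. Then an irregular point exists, and either $\chi(m)=0$, or $m=(2,3,l)$ with $3\le l\le5$.

Indeed $m\neq\nu$, but these signatures have the same support and the same entries equal to 2. If $\chi(m)>0$ and $m$ had at most two entries, or were $(2,2,l)$, then $\nu$ would have the same form. This would give $\chi(\nu)>0$.

**Lemma 3.** *In a reduced configuration with $g(N)\ge2$, $g(E)\le1$ and $k\ge17$, we have $C\cong\mathbb P^1$ and $F$ has exactly three branch points. Moreover $m=(2,3,l)$ with $3\le l\le5$, and $k\le8l$.*

*Proof.* By (4), irregular points have $m_c\ge k/8>2$. By (2), $\chi(m)\ge0$. So $(*)$ applies. There is then an irregular point, so (2) is strict and $\chi(m)>0$. Hence $m=(2,3,l)$, and $k\le 8m_c\le8l$ for an irregular $c$. ∎

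In particular $g(E)\le1$ forces $k\le40$. This is the first assertion of Theorem B.

For the second, suppose that $k\ge112$ and $-\chi(E)/d<k/42$. Since $k\le n$, inequality (2) gives $\chi(m)>-1/42$, so $\chi(m)\ge0$. Also
$$2-\chi(E)/d<2+k/42\le k/24.$$
By (4), every irregular point has $m_c>6$. This contradicts $(*)$ and proves Theorem B. ∎

## 4. Lowering the threshold over $\mathbb Q$

**Proposition 4.** *If a reduced configuration of size $k\ge17$ is defined over $\mathbb Q$, with $g(E)\le1$ and $E(\mathbb Q)\ne\emptyset$, then $g(N_f)\le1$.*

*Proof.* Suppose not. Then Lemma 3 applies, and (3) gives $\kappa\rho_c\le2$ at irregular points.

We shall enlarge configurations over $\mathbb C$ as follows. Suppose that $X'\to X$ is Galois of degree $s$, that $E'\to E$ is unramified, and that every $u_i$ lifts to a map $E'\to X'$. There are then $sk$ lifts. A function on $X'$ that equalizes all of them descends to $X$, and hence to $C$. So reducing the new configuration only replaces $E'$ by a curve between $E'$ and $E$.

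We call the result a *lift of degree $s$*. Its source has genus at most 1, and its Galois closure has genus at least 2. The set of ramification indices above each $c$ is unchanged, so $m_c,\nu_c,\rho_c$ are unchanged.

**Step 1: every ramification index of $F$ above $c$ is divisible by $m_c$.**

Suppose that an index $m'$ is not. Then $c$ is irregular, and $L=\operatorname{lcm}(m_c,m')\ge2m'$. Counting multiples of $m_c$ or $m'$ gives
$$\rho_c\ge\frac1{m_c}+\frac1{m'}-\frac1L-\frac1{\nu_c}\ge\frac1{m_c}+\frac1{m'}-\frac2L\ge\frac1{m_c}.$$
Since $\rho_c\le4/17$, we get $m_c=5$. Then $L=5m'$, so $\rho_c>1/5$ and $\kappa<10$. The same bound would hold for a lift of degree 2, whose size is at least 34. So by (3) no such lift exists. Also (3) forces $t=2$, and hence $\kappa=n\beta$.

We claim that some map $p$ from $X$, of degree $\kappa$, makes nine of the composites $pu_i$ equal.

If the blocks of Lemma 1 lie in $\Omega$, let $p$ be the quotient by the blocks. There are only two distinct composites $pu_i$, so nine of them coincide.

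Otherwise let $q:\Lambda\to\mathcal B$ be the quotient by the blocks, so that $|\mathcal B|=n/\kappa$. The $G$-set
$$W=\{(u_i\lambda,q\lambda):\lambda\in\Lambda,\ 1\le i\le k\}$$
maps two-to-one onto $\Omega$, and every $u_i$ factors through it. It is not transitive, since there is no lift of degree 2. So $W$ is the union of the graphs of two $G$-maps $p_1,p_2:\Omega\to\mathcal B$, each of degree $\kappa$. Every $i$ satisfies $p_1u_i=q$ or $p_2u_i=q$. This proves the claim.

Say $pu_1=\dots=pu_9$. Reduce the configuration $(u_1,\dots,u_9;f)$, obtaining $E_1\to X\to C_1$ over $\mathbb Q$. The map $X\to C_1$ has degree at least 9 and is a right factor of $p$, so it has degree exactly 9. Hence $\mathbb Q(E_1)$ is the Galois closure of $\mathbb Q(X)/\mathbb Q(C_1)$. In particular, $E_1$ has a finite group of $\mathbb Q$-automorphisms of order divisible by 9.

Finite subgroups of $\mathrm{PGL}_2(\mathbb Q)$ have order $1,2,3,4,6,8$ or $12$, and $E_1$ has a rational point. Therefore $g(E_1)=1$, and $E\to E_1$ is unramified. The map $E_1\to X$ induced by $u_1$ is Galois, so all ramification indices of $u_1$ lie in $\{1,2,3,4,6\}$.

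Let $\tau\ne1$ generate the Sylow 5-subgroup of $\langle\sigma_c\rangle$. It fixes exactly the points whose cycle length is prime to 5. Thus $\Lambda^\tau$ is nonempty, because of $m'$. Since the ramification indices of $u_1$ are prime to 5, we have $\Lambda^\tau=u_1^{-1}(\Omega^\tau)$. This gives a gap of width zero, contrary to Lemma 1.

**Step 2: a contradiction at the real place.**

Let $Z\to C$ be the Galois cover of signature $m=(2,3,l)$. It has genus 0, and its group $\Pi$ is $A_4$, $S_4$ or $A_5$. Let $X'$ and $E'$ be components of the normalizations of $X\times_CZ$ and $E\times_CZ$. Then $X'\to X$ is Galois, of degree $s$ say. By Step 1 and Abhyankar's lemma, $E'\to E$ is unramified. Every $u_i$ lifts, since $\Pi$ permutes the components of $X\times_CZ$ transitively.

Lemma 3 applied to this lift gives $17s\le8l$. So either $s=1$, or $s=2$ and $\Pi=A_5$.

Let $X_1$ be the curve with function field $\mathbb C(X)\cap\mathbb C(Z)$, so that $Z$ has degree $s$ over $X_1$. The signature $m$ determines $Z$ and is invariant under complex conjugation. Hence conjugation on $C$ lifts to $Z$. It follows also that $X_1$ and the maps $v_i:E\to X_1$ induced by the $u_i$ are defined over $\mathbb R$.

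Choose $P\in E(\mathbb R)$ such that $F(P)$ is not a branch point, and choose $Q\in Z$ above $F(P)$. Let $r$ be the lift of conjugation to $Z$ that fixes $Q$. It is an involution normalizing $\Pi$.

Let $\pi_i:Z\to X_1$ be the map over $C$ with $\pi_i(Q)=v_i(P)$. By uniqueness, $\pi_i$ carries $r$ to conjugation on $X_1$. Write $\pi_i=\pi_1\gamma_i$ with $\gamma_i\in\Pi$, and let $H$, of order $s$, be the group of $\pi_1$. Then
$$rHr=H,\qquad r\gamma_ir\gamma_i^{-1}\in H.\tag{5}$$

Let $\Pi'$ be the group generated by $H$ and the $\gamma_i$. The composites of the $v_i$ with $X_1=Z/H\to Z/\Pi'$ agree at $P$, and hence everywhere. Since the configuration is reduced, $\Pi'=\Pi$.

Realize the finite group $\langle\Pi,r\rangle$ in $O(3)$. Then $r$ is a reflection. If $s=1$, then by (5) the group $\Pi$ commutes with $r$ and preserves its mirror. This is impossible, since $\Pi$ acts irreducibly on $\mathbb R^3$.

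If $s=2$, the half-turn $j=-r$ normalizes the icosahedral group $\Pi$, so it belongs to $\Pi$. Let $V$ be its centralizer in $\Pi$, the unique Klein four-group in $\Pi$ containing $j$. By (5), $H\subset V$ and $\gamma_ij\gamma_i^{-1}\in jH\subset V$. So every $\gamma_i$ normalizes $V$. Then $V$ is normal in $\Pi'=A_5$, a contradiction. ∎

## 5. Proof of Theorem A

We use three results on the order of the rational torsion subgroup of an elliptic curve. Over a number field it is bounded in terms of the degree of the field [Me]. Over $\mathbb Q$ it is at most 16 [Ma]. Over $\mathbb Q$ it is at most 6 if the curve has complex multiplication [O].

**Lemma 5.** *Let $f:X\to C$ be defined over a number field $K$, with $g(N_f)\le1$. Let $c\in C(K)$ be a non-branch point. Then the number $k$ of $K$-points above $c$ satisfies the bounds of Theorem A.*

*Proof.* Choose a point $Q$ of $N=N_f$ above $c$. The pointed cover $(N,Q)$ is uniquely isomorphic to each of its Galois conjugates, so it descends to $K$. Thus $N$ is $\mathbb P^1_K$ or an elliptic curve, and $\operatorname{Gal}(\overline K/K)$ acts on the geometric Galois group $G$ of $N\to C$.

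For each rational point $x_i$ above $c$, the unique map $\pi_i:N\to X$ over $C$ with $\pi_i(Q)=x_i$ is defined over $K$. Its geometric Galois group $H_i\subset G$ is Galois-stable. Each $\pi_i$ has the form $\pi_1\gamma$ with $\gamma\in G$. We may assume that $|G|>4$.

Suppose first that $g(N)=0$ and $G$ is $A_4$, $S_4$ or $A_5$. Then $k\le60$. For $K=\mathbb Q$, the $k|H_1|$ elements $\gamma$ with $\pi_1\gamma\in\{\pi_1,\dots,\pi_k\}$ satisfy $\bar\gamma\gamma^{-1}\in H_1$, where the bar is complex conjugation. The fibers of $\gamma\mapsto\bar\gamma\gamma^{-1}$ are cosets of $G\cap\mathrm{PGL}_2(\mathbb R)$. This subgroup is cyclic or dihedral, hence proper, hence of order at most 12. So $k\le12$.

In the remaining cases, define a Galois-stable normal abelian subgroup $T\subset G$ as follows. If $g(N)=1$, it is the group of translations in $G$, of index at most 6. If $g(N)=0$, then $G$ is cyclic or dihedral, and $T$ is its largest cyclic subgroup, of index at most 2.

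Sort the $\pi_i$ into classes under precomposition with $T$. If $\pi_it$ is defined over $K$, then the image of $t$ in $T/(T\cap H_i)$ is Galois-invariant. So the class of $\pi_i$ injects into the invariant part of this quotient, which acts faithfully by $K$-automorphisms on $N_i=N/(T\cap H_i)$.

If $g(N)=0$, that invariant part is a cyclic subgroup of $\mathrm{PGL}_2(K)$. Its order $e$ satisfies $\cos(2\pi/e)\in K$, so it is bounded in terms of $[K:\mathbb Q]$. There are at most two classes. For $K=\mathbb Q$ we get $k\le2\cdot6$.

If $g(N)=1$, it is a subgroup of $N_i(K)_{\rm tors}$. There are at most six classes, so Merel's theorem bounds $k$.

Finally let $g(N)=1$ and $K=\mathbb Q$. The action on an invariant differential gives a Galois-equivariant character $\zeta$ of $G$ with kernel $T$. Write $\zeta(G)=\mu_r$ and $\zeta(H_1)=\mu_s$. The class of $\pi_i=\pi_1\gamma$ is determined by $\zeta(\gamma)^s$, which is a rational root of unity. So there are at most two classes, and $k\le32$ by Mazur's theorem.

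If moreover $g(X)=0$, then $s\ge2$. With one class we have $k\le16$. Two classes force $r\ge4$. In that case $N$ and all the $N_i$ have complex multiplication, and $k\le2\cdot6$. ∎

*Proof of Theorem A.* Suppose that infinitely many fibers of $h$ contain $k$ distinct $K$-points. Then some component of the $k$-th fiber power of $h$ has infinitely many $K$-points with distinct coordinates. This component is geometrically irreducible, and its normalization $E$ has genus at most 1 by Faltings' theorem. The projections form a configuration of size $k$ over $K$. Reduce it, obtaining $f:X\to C$.

If $k\ge41$, Theorem B gives $g(N_f)\le1$. If $K=\mathbb Q$ and $k\ge17$, Proposition 4 gives the same conclusion. All but finitely many points of $E(K)$ produce an unramified fiber of $f$ containing $k$ rational points. Lemma 5 now gives the bounds.

For sharpness, take an elliptic curve $J/\mathbb Q$ of positive rank with rational torsion group $T\cong\mathbb Z/2\times\mathbb Z/8$ [AM]. The maps
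$$J\to(J/T)/{\pm1},\qquad J/{\pm1}\to(J/T)/{\pm1}$$
have infinitely many fibers with 32 and 16 rational points respectively. The second map is a rational function over $\mathbb Q$. ∎

## 6. Proof of Theorem C

The principle that low genus forces almost Galois ramification is due to Do and Zieve (see [NZ]). Lemma 2 lets us apply it to an arbitrary component.

Let $\Omega,\Omega'$ be the fibers of $A,B$, and let $\Lambda\subset\Omega\times\Omega'$ be the fiber of $E$. Regard $\Lambda$ as the edge set of a bipartite graph. It is edge-transitive, with degree $a$ on $\Omega$ and $b$ on $\Omega'$. It is connected by our normalization of $A$ and $B$. Put
$$n=|\Omega|\ge b,\qquad M=g(E)+a+b,\qquad R_c=\sum_{(\xi,\eta)\in\Lambda}\Bigl|\frac1{e_c(\xi)}-\frac1{e_c(\eta)}\Bigr|,\qquad R=\sum_cR_c.$$
Adding (1) for the two maps $x,y:E\to\mathbb P^1$ gives $R\le4g(E)-4+2a+2b\le4M$.

For Euclidean $\theta$ we have
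$$a\Delta_\theta(A)=\sum_c\sum_{(\xi,\eta)\in\Lambda}\Bigl|\frac1{e_c(\xi)}-\frac1{\theta_c}\Bigr|,\qquad\sum_z\Bigl(1-\frac{e_A(z)}{\theta_{A(z)}}\Bigr)=2,\tag{6}$$
and likewise for $B$. The second identity is Riemann–Hurwitz.

**Upper bound.** Castelnuovo's inequality gives $M\le2ab$. Riemann–Hurwitz gives
$$2g(E)-2=\sum_c\sum_{(\xi,\eta)\in\Lambda}\Bigl(\frac1{\theta_c}-\frac1{\operatorname{lcm}(e_c(\xi),e_c(\eta))}\Bigr).$$
A term can be positive only if $\theta_c\le6$ and one of the two indices, say $e$, differs from $\theta_c$. The term is then at most $1/\theta_c\le7|1/e-1/\theta_c|$. So $2g(E)-2\le7\Delta$. By (6), $\Delta\ge2(a+b)$. Hence $M\le5\Delta$.

**Lower bound.** Assume that $M<ab/1680$. Then $R<ab/420$ and $n\ge b>1680$. We show that $\Delta\le168M$.

In this section let $m_c$ be a median value of $e_c$ on $\Omega$. For $0<t<1$, let $s_c(t)\le n/2$ be the number of $\xi\in\Omega$ for which $t$ lies strictly between $1/e_c(\xi)$ and $1/m_c$. Put
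$$\delta_c=\sum_{\xi\in\Omega}\Bigl|\frac1{e_c(\xi)}-\frac1{m_c}\Bigr|=\int_0^1s_c(t)\,dt.$$
Apply Lemma 2 to the set $\{1/e_c>t\}$ when $t>1/m_c$, and to $\{1/e_c<t\}$ when $t<1/m_c$. Integrating gives
$$R_c\ge\frac a{10}\int_0^1\min(s_c(t),b)\,dt.\tag{7}$$

Since $\min(s_c,b)\ge s_cb/n$, Riemann–Hurwitz for $A$ yields
$$\Bigl|\chi(m)-\frac2n\Bigr|\le\frac1n\sum_c\delta_c\le\frac{10R}{ab}<\frac1{42}.$$
Hence $0\le\chi(m)<1/40$. So $m$ is Euclidean, or is $(l,l')$ or $(2,2,l)$ with $l,l'>40$. Replacing the entries greater than 6 by $\infty$ gives a Euclidean $\theta$.

Suppose that $m_c\le6$. All other numbers $1/e$ are at distance at least $1/42$ from $1/m_c$. So $s_c$ takes its maximum value on an interval of length $1/42$. Since $R<ab/420$, inequality (7) shows that this maximum is less than $b$. Applying (7) again gives $\delta_c\le10R_c/a$.

Thus the points $z$ with $\theta_{A(z)}$ finite contribute at most $10R/a$ to $\Delta_\theta(A)$. By the second identity in (6), the other points contribute at most $2+10R/a$. Therefore $a\Delta_\theta(A)\le2a+20R$. The first identity in (6) and the triangle inequality give $b\Delta_\theta(B)\le a\Delta_\theta(A)+R$. Hence
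$$\Delta\le4a+41R\le168M.\qquad∎$$

## 7. Proof of Theorem D

Call a rational function *exceptional* if it is conjugate to $z^{\pm d}$, to plus or minus a Chebyshev polynomial, or to a Lattès map. Let $J_B$ be the Julia set of $B$ and $\mu_B$ its measure of maximal entropy. This measure has support $J_B$ and continuous local potentials, and $B^*\mu_B=(\deg B)\mu_B$.

**Levin's theorem** ([L, Theorem 1]; see [GNY, §2.4]). *Let $V$ be a disc centered at a point of $J_B$. Suppose there is an infinite normal family of holomorphic maps $\sigma:V\to\mathbb P^1$, without constant limits, such that $\sigma^{-1}(J_B)=V\cap J_B$ and $\sigma^*\mu_B=\mu_B$ on $V$. Then $B$ is exceptional.*

The idea of pulling back the curve comes from [GTZ]. Levin's theorem was applied to the dynamical Manin–Mumford problem in [GNY].

All the data are defined over a finitely generated field $K$. Since $\Gamma$ has finite fibers, neither $x_0$ nor $y_0$ is preperiodic. For the same reason, among the pairs $(i,j)$ giving points of $\Gamma$, each value of $i$ or $j$ occurs only finitely often.

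Put $d_A=\deg A$ and $d_B=\deg B$. For $n\ge0$, choose $m=m(n)$ such that $\lambda_n=d_A^n/d_B^m$ lies in $(1/d_B,1]$. The preimage of $\Gamma$ under $(A^n,B^m)$ has infinitely many $K$-points. So it has a geometrically irreducible component $\Gamma_n$, defined over $K$, with infinitely many $K$-points. Its normalization $E_n$ has genus at most 1, by Faltings' theorem for finitely generated fields [FW]. The degrees $a_n,b_n$ of $x,y$ on $E_n$ satisfy $b_n/a_n=\lambda_nb_0/a_0$.

**Step 1: the theorem holds if $a_n$ is bounded.**

Use a Moriwaki height on $\mathbb P^1(\overline K)$ [Mo]. It has the usual functorial properties, and only finitely many points have bounded height and bounded degree over $K$. Let $\hat h_A,\hat h_B$ be the associated canonical heights. On $\Gamma$ we have $\hat h_B(y)\le c(\hat h_A(x)+1)$ for some constant $c$. Since $\lambda_n\le1$, the same inequality holds on every $\Gamma_n$.

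Fix an integer $L>2\sup a_n\cdot\sup b_n$. The points of $\bigcup_n\Gamma_n$ with $x\in\{1,\dots,L\}$ have bounded height and degree, so they form a finite set. Each $\Gamma_n$ contains at least $L$ of them, and by Bézout's theorem two distinct $\Gamma_n$ cannot share $L$ points. Hence only finitely many curves occur.

Choose $n<n'$ with $m(n)<m(n')$ and $\Gamma_n=\Gamma_{n'}$. Then $(A^{n'-n},B^{m(n')-m(n)})$ preserves $\Gamma$.

**Step 2: if $a_n$ is unbounded, then $A$ and $B$ are exceptional.**

We pass to subsequences freely, starting with one on which $a_n\to\infty$ and $\lambda_n\to\lambda>0$.

Fix $L$ disjoint discs centered at points of $J_A$. The map $x:E_n\to\mathbb P^1$ has total ramification at most $2a_n$. A component of degree $e\ge2$ of the preimage of a disc carries ramification at least $e-1\ge e/2$. Also $y^{-1}\{0,1,\infty\}$ has at most $3b_n$ points. So one of the discs, $U$, carries at least
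$$a_n-(4a_n+3b_n)/L$$
distinct holomorphic functions $\phi:U\to\mathbb C\setminus\{0,1\}$ with graph in $\Gamma_n$. Choose $L$ so that this number is at least $a_n/2$ for all $n$. We may assume that $U$ is independent of $n$.

Since $(A^n(x),B^m(\phi(x)))\in\Gamma$, there are at most $a_0$ possibilities for the function $B^m\circ\phi$. So at least $a_n/(2a_0)$ of the branches $\phi$ give the same function. By Montel's theorem, all the branches lie in a fixed compact metrizable family of maps $U\to\mathbb P^1$. We can therefore choose branches $\phi_n\ne\psi_n$ converging to the same limit $\phi$, with
$$B^m\circ\phi_n=B^m\circ\psi_n.$$

On $E_0$ the measure $b_0x^*\mu_A-a_0y^*\mu_B$ has total mass zero, so it equals $dd^cv$ for a continuous function $v$. The map $(A^n,B^m\circ\phi_n):U\to\Gamma$ lifts to $E_0$. Pulling back gives
$$b_0\lambda_n\mu_A-a_0\phi_n^*\mu_B=d_B^{-m}\,dd^cv_n,\qquad |v_n|\le\sup|v|.$$
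In the limit, $a_0\phi^*\mu_B=b_0\lambda\mu_A$ on $U$. Thus $\phi$ is nonconstant and maps $J_A\cap U$ into $J_B$.

Since $J_A$ is perfect, some point of $J_A\cap U$ is not critical for $\phi$. On a small disc $V$ centered at its image, the maps $\sigma_n=\psi_n\circ\phi_n^{-1}$ are defined for large $n$. They converge to the identity, differ from it, and satisfy $B^m\circ\sigma_n=B^m$. This last identity shows that they preserve $J_B$ and $\mu_B$. By Levin's theorem, $B$ is exceptional. Exchanging the coordinates shows the same for $A$.

**Step 3: the theorem holds if $A$ and $B$ are exceptional.**

Here $A$ and $B$ are quotients of affine self-maps $\alpha,\beta$ of groups $G_1,G_2$, each of which is $\mathbb G_m$ or an elliptic curve. Taking fixed points as origins makes $\alpha,\beta$ endomorphisms. The points $x_0,y_0$ lift to non-torsion points $P,Q$.

Some component $\widetilde\Gamma\subset G_1\times G_2$ of the preimage of $\Gamma$ contains infinitely many points $(\alpha^iP,\beta^jQ)$. These lie in a finitely generated group. By the Mordell–Lang theorem for semiabelian varieties [V], $\widetilde\Gamma$ is a coset of a connected one-dimensional subgroup $H$.

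Both $G_1$ and $G_2$ map isogenously onto $G_3=(G_1\times G_2)/H$. We may therefore regard $\alpha,\beta$ as elements of the number field $k_0=\operatorname{End}(G_3)\otimes\mathbb Q$. Neither is a root of unity. In the $k_0$-vector space $G_3(\mathbb C)\otimes\mathbb Q$, our pairs $(i,j)$ satisfy
$$\alpha^iP'+\beta^jQ'=w,$$
where $P',Q'\neq0$ and $w$ are fixed.

If $w\ne0$, apply a linear form that vanishes at none of $P',Q',w$. This gives infinitely many solutions of a two-variable unit equation, contrary to the Siegel–Mahler theorem. So $w=0$.

Take two of the pairs, $(i,j)$ and $(i+r,j+s)$, with $r,s\ge1$. Then $\alpha^r=\beta^s$ in $k_0$. Hence $(\alpha^r,\beta^s)$ acts as a scalar on the Lie algebra of $G_1\times G_2$, and so preserves $H$. It maps $\widetilde\Gamma$ onto a coset of $H$ that meets $\widetilde\Gamma$, hence onto $\widetilde\Gamma$. Therefore $(A^r,B^s)(\Gamma)=\Gamma$. ∎
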